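\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Non-regular Lagrangian slice discs]{Non-regular Lagrangian slice discs in four-dimensional Weinstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Lagrangian disc with Legendrian boundary in a simply connected four-dimensional Weinstein domain which is not regular, and not even homotopy-ribbon. This gives a non-Weinstein Liouville domain that becomes Weinstein after a single handle attachment, a non-regular Lagrangian two-sphere, and a symplectic disc in a Stein domain that is not isotopic to a complex curve. We also construct a Lagrangian disc which is handle-ribbon but not regular. The examples come from cancelling a Liouville cobordism that contains a three-handle against a Weinstein two-handle.
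\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{A Lagrangian slice disc which is not regular}

Following Eliashberg--Ganatra--Lazarev \cite{EGL}, an exact Lagrangian in a Weinstein cobordism is called regular if the Weinstein structure can be deformed until the Liouville flow preserves the Lagrangian. Regularity makes a Lagrangian accessible to handle calculus. For a disc, it means that the disc is the co-core of a handle. Whether all exact Lagrangian fillings in Weinstein domains are regular is asked in \cite[Problem 2.5]{EGL} and \cite[Problem 5.1]{Revisited}.

The non-regular Lagrangians in the literature live in cobordisms with a non-empty concave end. They include the caps of Eliashberg--Murphy \cite{Caps} and Lin \cite{Lin}, and the concordances of Dimitroglou Rizell--Golovko between stabilised knots \cite{DRG1} and between fillable knots \cite{DRG2}; see also Guadagni \cite{Guadagni}. These concordances are non-regular because their exteriors need three-handles. That obstruction vanishes for orientable fillings in $B^4$, which are ribbon by work of Boileau--Orevkov \cite{BO}. We show that in other Weinstein domains it is present already for discs.

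\begin{thm}\label{thm:main}
There exist a simply connected four-dimensional Weinstein domain $W$, a Lagrangian disc $D\subset W$ with Legendrian boundary $\Lambda\subset\partial W$, and a surjection
$$\pi_1(W\setminus D)\to S_3$$
onto the symmetric group under which $\pi_1(\partial W\setminus\Lambda)$ has image of order two. In particular, $W\setminus D$ is not homotopy equivalent to a two-dimensional complex, and $D$ is not regular for any Weinstein structure on $W$.
\end{thm}

\begin{remark}
The recent preprint \cite{BRW} by Breen--Roy--Wang states that every Lagrangian disc in a four-dimensional Weinstein domain is a co-core, up to Weinstein deformation equivalence. Theorem \ref{thm:main} contradicts that statement in this generality, since our obstruction is invariant under diffeomorphisms. We use no result from \cite{BRW}, and we do not attempt to locate the discrepancy in its argument. Our example has no bearing on the case $W=B^4$, which is the one needed for the applications of \cite{BRW} to knots in $S^3$.
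\end{remark}

We say that a Liouville domain is \emph{of Weinstein type} if it is Liouville homotopic to a Weinstein domain.

\begin{cor}\label{cor:main}
The following exist in dimension four.
\begin{enumerate}
\item A Liouville domain which is not homotopy equivalent to a two-dimensional complex, but which becomes of Weinstein type after attaching one Weinstein two-handle.
\item A non-regular Lagrangian sphere in a Weinstein domain which meets a properly embedded Lagrangian disc transversely in a single point.
\item A symplectic disc with transverse boundary in a Stein domain whose exterior admits no Stein structure. This disc is not smoothly isotopic to a complex curve for any Stein structure on the domain.
\item Non-regular connected exact Lagrangian fillings of Legendrian knots, of every genus, in a fixed Weinstein domain.
\end{enumerate}
\end{cor}

By Part (1), a Liouville subdomain of a Weinstein domain need not be of Weinstein type. The sphere in Part (2) is homologically primitive, so it satisfies the necessary condition for regularity in \cite[Lemma 2.4]{EGL}. Part (3) answers \cite[Question 1.1]{BRW} negatively, and shows that the theorem of Boileau--Orevkov does not extend to all Stein domains.

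\subsection{A non-regular disc which is handle-ribbon}

A properly embedded disc is \emph{handle-ribbon} if its exterior is a two-handlebody, i.e.~can be built from handles of index at most two. One might hope that this smooth condition characterises the regular discs. This also fails.

\begin{thm}\label{thm:ribbon}
The pair $(W,D)$ in Theorem \ref{thm:main} can be chosen so that, after attaching one Weinstein two-handle to $W$ in the complement of $\Lambda$, the disc $D$ is handle-ribbon but still not regular.
\end{thm}

Here the obstruction comes from pseudoholomorphic spheres; see Proposition \ref{prop:stab}. The theorem complements the result of Casals \cite{Casals} that a regular concordance need not be decomposable. We do not know whether the knot $\Lambda$ bounds some other disc which is regular, and we do not address the regularity of fillings of higher genus in $B^4$.

\subsection{Outline of the construction}

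In Section \ref{sec:cap} we construct a Liouville cobordism $Z$ that can be attached along any thickened pre-Lagrangian torus. It cuts the boundary open along the torus and closes up the two sides separately, so it contains a three-handle. Wendl \cite{Wendl} has constructed non-exact cobordisms with this effect, and Liouville domains with disconnected boundary go back to McDuff \cite{McDuff91}. Our exact version uses the flexibility of contact structures transverse to a circle fibration over a surface of high genus, which is familiar from the work of Giroux \cite{Giroux} and Honda \cite{Honda}.

The main step is the cancellation result in Section \ref{sec:cancel}. Suppose that the torus lies in the boundary of a Weinstein domain, that it has a sufficiently thick neighbourhood, and that the belt circle of a two-handle crosses this neighbourhood once. Then attaching $Z$ gives a domain of Weinstein type.

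In Section \ref{sec:disc} we find such a torus, together with a Lagrangian disc $D$, starting from a quotient of a product of surfaces by $S_3$. In an $S_3$-cover of the complement of $D$, the lifts of the torus cut the boundary into three pieces. After attaching $Z$, this cover has disconnected boundary. Covers branched along the Lagrangian are also what detects non-regularity in \cite{DRG1}.

\section{Preliminaries}

\subsection{Liouville domains and regular discs}

We refer to \cite{CE} for background. Liouville domains and cobordisms are compact, corners are rounded, and contact embeddings preserve co-orientations. Liouville vector fields are denoted by $\zeta$. A cobordism is Weinstein if $\zeta$ is gradient-like for a Morse function, called a \textbf{Lyapunov function}. We impose no boundary condition on this function, since it can be made constant on $\partial_\pm$ by an interpolation in collars.

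Two Liouville domains are \textbf{equivalent} if they are related by a diffeomorphism and a Liouville homotopy. Their completions are then identified by a diffeomorphism that preserves the Liouville form up to the differential of a compactly supported function; see \cite[Section 11.2]{CE} and \cite[Section 2]{Seidel}. Lagrangian fillings can thus be carried from one domain to the other. It therefore suffices to construct our examples in domains of Weinstein type.

An exact Lagrangian $L$ with possibly empty Legendrian boundary in a Weinstein domain $W$ is \textbf{regular} if some Weinstein homotopy, during which $L$ stays Lagrangian with Legendrian boundary, makes $\zeta$ tangent to $L$.

A Lagrangian disc $D$ with Legendrian boundary in a Liouville domain $W$ has a standard neighbourhood. Using it, one presents $W$ up to equivalence as a Liouville domain $X$ with one Weinstein handle attached, whose co-core is $D$; compare \cite{CET}. This can be done in families, so the equivalence class of $X$ depends only on the deformation class of $(W,D)$. We call $X$ the \textbf{exterior} of $D$.

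\begin{lem}[{\cite[Lemma 2.2 and Proposition 2.3]{EGL}}]\label{lem:regular}
Let $L$ be a regular Lagrangian in a connected four-dimensional Weinstein domain $W$. Then $\pi_1(\partial W\setminus\partial L)\to\pi_1(W\setminus L)$ is surjective. If $L$ is a disc, then its exterior is of Weinstein type.
\end{lem}

For the first statement, note that the complement of a neighbourhood of $L$ is a Weinstein cobordism. Turned upside down, it only has handles of index at least two.

\subsection{Attaching a cobordism along a subset}\label{sec:attach}

Let $Z$ be a Liouville cobordism. The points of $\partial_-Z$ whose forward trajectories never reach $\partial_+Z$ form a compact set. If this set lies in the interior of a compact codimension zero submanifold $U\subset\partial_-Z$, we say that $Z$ is \textbf{supported} in $U$. Let $Z_U$ be the result of deleting from $Z$ the trajectories that start outside $U$, and put $\partial_+Z_U=Z_U\cap\partial_+Z$.

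Let $V$ be a Liouville domain and $j\colon U\to\partial V$ a contact embedding. After moving $\partial V$ along the Liouville flow, $j$ preserves the contact forms. Glue $Z_U$ to $V$ using $j$, and fill in a piece of the symplectisation over the rest of $\partial V$. This gives a Liouville domain $V\cup_jZ$ with boundary
$$(\partial V\setminus j(U))\cup\partial_+Z_U.$$
Its equivalence class is unchanged by shrinking $U$, by a contact isotopy of $j$, and by a Liouville homotopy of $V$, with $j$ carried along by Gray stability. Attachments along disjoint subsets of $\partial V$ commute. A Lagrangian filling in $V$ whose boundary avoids $j(U)$ extends cylindrically to $V\cup_jZ$. If $Z$ is Weinstein, the construction is a sequence of Weinstein handle attachments.

\subsection{Toric layers}

Let $S^1=\R/\Z$, and give $T^*T^2$ the form $p_1dq_1+p_2dq_2$. We regard $S^*T^2$ as the product of $T^2$ with the circle of rays in the $p$-plane. For a closed arc $I$ of rays, write
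$$\T_I=T^2\times I\subset S^*T^2.$$
A \textbf{layer} in a contact manifold is a contact embedding of some $\T_I$. It is \textbf{wide} if the angle of $I$ is greater than $\pi$, and \textbf{narrow} if the angle is less than $\pi$. The action of $SL_2(\Z)$ on $T^*T^2$ preserves these notions.

\begin{lem}\label{lem:sl2}
A closed arc of angle less than $\pi$ can be moved into any given open arc by an element of $SL_2(\Z)$.
\end{lem}
\begin{proof}
After separate changes of basis, the first arc lies in $\{p_2>0\}$ and the second contains the ray through $(1,0)$. Apply $(p_1,p_2)\mapsto(p_1+np_2,p_2)$ with $n\gg0$.
\end{proof}

All of our wide layers come from the following lemma, which is proved in Appendix \ref{app}.

\begin{lem}\label{lem:widen}
There is an integer $g_0$ with the following property. Let $S$ be a compact connected oriented surface of genus at least $g_0$, and $\beta$ a one-form with $d\beta>0$. Assume that $\beta=r\,dt$ on a collar $(1-\delta,1]_r\times S^1_t$ of a boundary component $\gamma$. Then the germ of this collar along $\gamma$ extends to a contact embedding
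$$\big([-3,1]_r\times S^1_t\times S^1_\phi,\ \ker(d\phi+r\,dt)\big)\hookrightarrow\big(S\times S^1_\phi,\ \ker(d\phi+\beta)\big).$$
Moreover, suppose that $c\subset S$ is a properly embedded arc from the point $t=0$ of $\gamma$ to another boundary component, with $\beta|_{Tc}=0$. Then we can arrange that the preimage of $c\times\{0\}$ is $\{t=\phi=0\}$.
\end{lem}

\section{A Liouville cobordism that caps off a torus}\label{sec:cap}

Let $\Sigma$ be a Weinstein surface of genus $g_0$ with connected boundary, whose Liouville form $\beta$ has integral one over $\partial\Sigma$. Consider the Weinstein domain $E=\Sigma\times D^*S^1$.

\begin{prop}\label{prop:cap}
There is a Liouville cobordism $Z$ with $\partial_-Z=S^*T^2$, supported in a narrow layer $U=\T_{I_0}$, such that:
\begin{enumerate}
\item $D^*T^2\cup Z$ is equivalent to $E$; and
\item $\partial_+Z_U$ has two components, each bounded by one torus.
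\end{enumerate}
\end{prop}

\begin{proof}
The completion $\widehat E=\widehat\Sigma\times T^*S^1$ has the Liouville form $\lambda=\beta+p\,d\phi$, where $\beta=r\,dt$ on the end $\{r\ge1\}$ of $\widehat\Sigma$. The contact boundary of $E$ thus contains the layer over the rays from $(r,p)=(1,-1)$ to $(1,1)$. Adjacent to it is the piece $\Sigma\times S^1\subset\{p=1\}$, with contact form $d\phi+\beta$. By Lemma \ref{lem:widen} the layer extends counterclockwise up to the ray through $(-3,1)$. Each torus of the extended layer separates $\partial E$, being isotopic to $\partial\Sigma\times S^1$.

The symplectisation of this layer is a subset $T^2\times P\subset\widehat E$ on which $\lambda=r\,dt+p\,d\phi$ in the coordinates of the layer. Here $P\subset\R^2\setminus\{0\}$ is a sector whose interior contains all rays in $\{r+2p\ge0\}$.

Choose a closed one-form $\eta$ on $\widehat E$, representing the generator of $H^1(T^*S^1)$, which outside $E$ is pulled back from $\partial E$ and equals $d\phi$ in the coordinates of the layer. Outside $E$, its dual vector field decays exponentially along the Liouville flow. So for each $a>0$ the forms $\lambda-s\eta$, $s\in[0,a]$, are a Liouville homotopy on a sufficiently large copy $E'\subset\widehat E$ of $E$.

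Take $a$ so large that the half-plane $\{r+2p\ge2a\}$ and the unit disc centred at $(0,a)$ lie in $P$, with the tori over them lying outside $E$. There we have
$$\lambda-a\eta=r\,dt+(p-a)\,d\phi.$$
The tori over the unit disc thus form a Liouville subdomain $D^*T^2$ of $(E',\lambda-a\eta)$, for $E'$ large. Let $Z$ be the complementary cobordism. Then (1) holds.

The trajectories that leave $D^*T^2$ in a direction with $r+2(p-a)\ge0$ stay over the half-plane, so they reach $\partial E'$. By compactness, $Z$ is supported in a narrow layer $U$. The manifold $\partial_+Z_U$ is the complement in $\partial E'$ of a thickened torus. This torus separates, because the trajectories in the direction $(0,1)$ end on a torus of the extended layer. This proves (2).
\end{proof}

We fix $Z$ and $U$ for the rest of the paper. Smoothly, $D^*T^2$ is a collar $U\times[0,1]$ attached to $Z_U$. Hence $Z_U$ is diffeomorphic to $E$.

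\section{Cancelling the cap against a Weinstein handle}\label{sec:cancel}

\begin{thm}\label{thm:cancel}
Let $V$ be obtained from a four-dimensional Weinstein domain $V'$ by attaching a Weinstein two-handle with belt circle $K\subset\partial V$. Assume that $\T_I\subset\partial V$ is a wide layer with $K\cap\T_I=\{0\}\times I$. Then there is a contact embedding $j\colon U\to\Int\T_I$, which is a homotopy equivalence, such that $V\cup_jZ$ is of Weinstein type.
\end{thm}

We will find a new handle decomposition of $V$ that starts from $V'\sqcup D^*T^2$, and in which a layer of $S^*T^2$ flows into $\T_I$ without meeting any further handle. The cobordism $Z$ can then be moved down to $D^*T^2$, where Proposition \ref{prop:cap} applies. The new decomposition is of the kind arising from Avdek's Liouville connect sum \cite{Avdek}, but we construct it directly.

By Lemma \ref{lem:sl2}, we may assume that the complement of $\Int I$ lies in the open positive quadrant.

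\subsection{A model for the handle}

On $T^*S^1$ consider the Liouville form and vector field
\begin{gather*}
\lambda_\epsilon=p\,dq+\epsilon\,d(p\sin2\pi q),\\
\zeta_\epsilon=(1+2\pi\epsilon\cos2\pi q)\,p\,\partial_p-\epsilon\sin2\pi q\,\partial_q.
\end{gather*}
For small $\epsilon>0$ there is a source at $(q,p)=(1/2,0)$ and a saddle at the origin. Delete the source and its upward trajectory, and set
$$C=T^*S^1\setminus\{q=1/2,\ p\ge0\}.$$
The subset $C\times C\subset T^*T^2$ is invariant under the Liouville flow of $\lambda_\epsilon\oplus\lambda_\epsilon$. It contains a single zero, of index two, with stable manifold $\{p=0\}$ and unstable manifold $\{q=0\}$. Every trajectory with $p\neq0$ crosses $T^3=\{|p|=1\}$ once.

Let $\xi_\epsilon$ be the induced contact structure on $T^3$, so that $(T^3,\xi_0)=S^*T^2$, and let $K_0=\{q=0\}\subset T^3$. Let $G\subset T^3$ be the graph formed by the two circles and the arc
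\begin{gather*}
\{q_1=1/2,\ p=(1,0)\},\qquad\{q_2=1/2,\ p=(0,1)\},\\
\{q_1=q_2=1/2,\ p_1\ge0,\ p_2\ge0\}.
\end{gather*}
It is disjoint from $C\times C$.

\begin{lem}\label{lem:embed}
Fix $\epsilon>0$ sufficiently small. Let $\kappa\subset T^3\setminus G$ be a compact set that contains $K_0$ and $T^3_-=\{p_1\le0,\ p_2\le0\}$. Then a neighbourhood of $\kappa$ in $(T^3,\xi_\epsilon)$ has a contact embedding $\iota$ into $\partial V$ with $\iota(K_0)=K$, which restricts to a homotopy equivalence $T^3_-\to\Int\T_I$.
\end{lem}

\begin{proof}
The circle $K_0$, the two circles of $G$, and the fibre containing the arc of $G$ are Legendrian for every $\epsilon$. They are therefore preserved by the Gray isotopy. We get a contactomorphism $(T^3,\xi_\epsilon)\to(T^3,\xi_0)$ preserving $K_0$ and $G$. For small $\epsilon$, the image of $T^3_-$ is disjoint from the tori over the closed positive quadrant.

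Shrink $I$ slightly, and apply the Legendrian neighbourhood theorem to the remaining arc of $K$. This extends the layer to a contact embedding into $\partial V$ of a neighbourhood $N$ of $\T_I\cup K_0\subset S^*T^2$, taking $K_0$ to $K$.

Consider the contact flow on $S^*T^2$ induced by
$$\dot q_i=-\sin2\pi q_i,\qquad\dot p_i=2\pi p_i\cos2\pi q_i.$$
It preserves $K_0$ and the signs of $p_1$ and $p_2$. It remains to show that it moves every compact subset of $T^3\setminus G$ into $N$, since $\iota$ can then be taken to be the composition of the three maps.

Only points with $p_1,p_2>0$ need attention. For some $\delta>0$, each such point of the compact set satisfies one of the following, possibly after exchanging the indices:
\begin{itemize}
\item[(a)] both $q_1$ and $q_2$ have distance at least $\delta$ from $1/2$;
\item[(b)] $q_2$ has distance at least $\delta$ from $1/2$, and $p_2\ge\delta$.
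\end{itemize}
In case (a), $q(t)\to0$ uniformly. In case (b), $q_2(t)\to0$ and $p_2(t)\to\infty$ uniformly. Further, $p_1$ decreases while $|q_1-1/2|<1/4$, and $p_1\sin2\pi q_1$ is conserved. Hence $p_1(t)$ is uniformly bounded as long as $q_1(t)$ stays outside a given neighbourhood of $0$. So for large $t$, either $q(t)$ is close to $0$, or the ray through $p(t)$ is close to the ray through $(0,1)$. In both cases the point lies in $N$.
\end{proof}

\subsection{Creating a torus in the model}

\begin{lem}\label{lem:deform}
There is a compactly supported function $h$ on $C\times C$ for which $\lambda'=\lambda_\epsilon\oplus\lambda_\epsilon+dh$ has the following properties.
\begin{enumerate}
\item Its Liouville vector field $\zeta'$ has a Lyapunov function on any given compact set.
\item It has a Liouville subdomain $\Theta$ equivalent to $D^*T^2$. Under this equivalence, some $\T_{I_1}\subset S^*T^2$ corresponds to a layer in $\partial\Theta$ whose forward trajectories stay in $\{p_1<0,\ p_2<0\}\setminus\supp h$. The inclusion of this layer into $\{p_1<0,\ p_2<0\}$ is a homotopy equivalence.
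\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step (1): One factor.} The complement of $\{q=0\}$ in $C$ consists of an open interval of trajectories leaving the deleted source. It is thus a symplectisation $(\R^2_{s,z},e^s\,dz)$. Inside it, create a cancelling pair consisting of a source and a saddle \cite[Section 12.6]{CE}. This gives a form $\mu=\lambda_\epsilon+df$, with $f$ compactly supported, and a Lyapunov function $\psi$ for $\mu$ on $C$.

Above the support of $f$, the trajectories in some interval of $z$-values come from the new source. Orientation-preserving diffeomorphisms of the $z$-axis lift to the symplectisation. So we may assume that this interval contains both stable separatrices of the old saddle. The new source and the old saddle are then the only zeros in a Liouville annulus $O\subset(C,\mu)$.

The end $\{p\ll0\}$ consists of the trajectories between the two separatrices, together with an unstable separatrix. All of these come from $O$. After enlarging $O$ along the flow, one of its boundary components is thus a circle $\gamma=\{p=-p_0\}$, $p_0>0$, lying below $\supp f$.

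\emph{Step (2): Cut-off functions.} Reparametrise $z$ so that the two stable separatrices lie in $\{|z|<1\}$. We count $\{q=0\}$ as a part of this region. Choose a Lyapunov function $\psi_0$ for $\zeta_\epsilon$ on $C$ that equals $s$ on $\{|z|\ge1\}$, and for which the sets
$$B_c=\{|z|\le c,\ |\psi_0|\le c\},\qquad c\ge1,$$
are compact. For instance, interpolate between $\log(p^2+1+\cos2\pi q)$ and $s$ by a cut-off function of $z$. Fix $c$ with $O\cup\supp f\subset\Int B_c$.

Let $\theta$ be an even bump function, non-increasing on $[0,\infty)$, equal to one on $[-c,c]$, and supported in $(-c-1,c+1)$. The function
$$u=\big(1-\theta(z)\theta(\psi_0)\big)\psi_0$$
vanishes on $B_c$, equals $\psi_0$ outside $B_{c+1}$, and satisfies $\zeta_\epsilon u\ge0$.

Next let $\chi=\chi_1(\psi_0)\chi_2(z)$, where the $\chi_i\colon\R\to[0,1]$ are compactly supported and equal to one on $[-c-2,c+2]$. Write $X_g$ for the vector field symplectically dual to $dg$. The function $X_\chi u$ vanishes for $|z|\le c+2$. For $|z|\ge c+2$ we have $\zeta_\epsilon u=1$ and $|X_\chi u|=\chi_1(s)e^{-s}|\chi_2'(z)|$. Choosing first $\chi_1$, and then $\chi_2$ with sufficiently small derivative, we obtain
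\begin{equation}\label{eq:cutoff}
\max|f|\cdot|X_\chi u|\le\tfrac12\,\zeta_\epsilon u.
\end{equation}

\emph{Step (3): The product.} For $(x,y)\in C\times C$ put
$$h(x,y)=f(x)\chi(y)+\chi(x)f(y).$$
On $B_{c+2}\times B_{c+2}$ we have $\lambda'=\mu\oplus\mu$. The first component of $\zeta'$ is
$$\zeta_\epsilon+\chi(y)X_f+f(y)X_\chi,$$
and the second is given by the symmetric formula. Since $X_fu=0$, inequality \eqref{eq:cutoff} gives
$$\zeta'\big(u(x)+u(y)\big)\ge\tfrac12\big((\zeta_\epsilon u)(x)+(\zeta_\epsilon u)(y)\big).$$
The right-hand side is non-negative, and is positive outside $B_{c+1}\times B_{c+1}$. Hence on any given compact set
$$\Phi=\psi(x)+\psi(y)+m\big(u(x)+u(y)\big)$$
is a Lyapunov function for $m\gg0$. This proves (1).

Let $\Theta$ be $O\times O$, with the corners rounded in the toric coordinates given by the Liouville collars of $\partial O$. Choose a diffeomorphism from $O$ to an annulus $\{-a\le p\le b\}\subset(T^*S^1,p\,dq)$ that preserves the Liouville forms near the boundary. Linear interpolation of the forms in each factor gives an equivalence from $\Theta$ to a star-shaped domain in $T^*T^2$. It is stationary near the corners, and the rounded corner at $\gamma\times\gamma$ provides the layer in (2).
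\end{proof}

\subsection{Proof of Theorem \ref{thm:cancel}}

Let $\kappa'\subset T^3\cap(C\times C)$ consist of $K_0$ and of the points whose trajectories for $\lambda_\epsilon\oplus\lambda_\epsilon$ meet $\Theta\cup\supp h$. Trajectories that pass close to a compact part of the stable manifold exit close to $K_0$, so $\kappa'$ is compact. Let $\iota$ be given by Lemma \ref{lem:embed} for $\kappa=\kappa'\cup T^3_-$.

After a Weinstein homotopy, the Liouville form of $V$ near the centre of the two-handle is isomorphic to $\lambda_\epsilon\oplus\lambda_\epsilon$ near the origin \cite[Section 12.3]{CE}. Following the flows, this isomorphism induces a germ of a contact embedding $\iota_0$ along $K_0$, with $\iota_0(K_0)=K$. Exchanging the two factors if necessary, we may assume that $\iota_0$ and $\iota$ induce the same orientation of $K$. By uniqueness of Legendrian neighbourhoods, the two germs then differ by a contact isotopy of $\partial V$. The conclusion of the theorem is unaffected if we move the layer by such an isotopy. So we may assume that $\iota=\iota_0$ near $K_0$.

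Let $Y$ be a small open neighbourhood of $\kappa'$ in $T^3$. Let $\mathcal U\subset C\times C$ be the union of the stable manifold and the trajectories through $Y$. The map $\iota$ and the local isomorphism extend along the flows to an open embedding $\mathcal U\hookrightarrow\widehat V$ that preserves the Liouville forms. Its image is disjoint from the skeleton of $V'$. We use it to regard $\Theta$ as a subset of $\widehat V$, and $h$ as a compactly supported function on $\widehat V$. Shrink $V'$ and enlarge $V$ along the flow until $\Theta\cup\supp h$ lies in the interior of $V\setminus V'$. Adding $dh$ to the Liouville form does not change the equivalence class of $V$, nor its boundary.

Choose a function $\nu\colon\partial V\to[0,1]$, supported in $\iota(Y)$ and equal to one near $\iota(\kappa')$. Extend it to $V\setminus\Int V'$ so that it is constant along the old trajectories and equal to one on the stable manifold of the handle. Since $\nu=1$ near $\supp h$, it is also constant along the new trajectories. Let $\Phi_0$ be the old Lyapunov function, and take $\Phi$ from Lemma \ref{lem:deform} for the compact set $\supp\nu\subset\mathcal U$. Then $\nu\Phi+(1-\nu)\Phi_0$ is a Lyapunov function for the new Liouville vector field on $V\setminus\Int V'$.

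Thus $V$ is equivalent to the union of $V'\sqcup\Theta$ with a Weinstein cobordism $Z'$. By Lemma \ref{lem:deform}(2), $Z'$ is supported away from the layer $\T_{I_1}\subset\partial\Theta$. Following the trajectories embeds this layer in $\iota(T^3_-)\subset\Int\T_I$ by a homotopy equivalence. Use Lemma \ref{lem:sl2} to move $U$ into $\T_{I_1}$, and let $j\colon U\to\Int\T_I$ be the composition.

The attachments of $Z$ and $Z'$ commute, and $SL_2(\Z)$ acts on all of $T^*T^2$. Hence $V\cup_jZ$ is equivalent to the result of attaching $Z'$ to $V'\sqcup(D^*T^2\cup Z)$. By Proposition \ref{prop:cap}(1), this is of Weinstein type. \qed

\section{Constructing the disc (Proof of Theorem \ref{thm:main})}\label{sec:disc}

\subsection{A surface with an action of $S_3$}

Let $\Delta\subset\C$ be the unit disc. The group $\Gamma=S_3$ acts on $\Z/3\times\Delta$ by
$$\varrho(k,z)=(k+1,z),\qquad\sigma(k,z)=(-k,-z).$$
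Since $\varrho$ is a commutator, the one-holed torus has a regular $\Gamma$-cover $\widetilde H$ with boundary monodromy $\varrho$. Choose a short arc $b\subset\partial\widetilde H$ such that, for all $g\in\Gamma$, the translate of $b$ that follows $gb$ along the oriented boundary is $g\varrho b$.

Take an arc $a\subset\{0\}\times\partial\Delta$ in the open first quadrant. Join $ga$ to $gb$ by a band for each $g\in\Gamma$, equivariantly and respecting orientations. Repeat this with a second copy of $\widetilde H$ and an arc in the open second quadrant. We get a connected oriented surface $A^0$.

When $\partial A^0$ passes through the first or second quadrant of a disc, the index $k$ increases by one. Since $\sigma\varrho=\varrho^{-1}\sigma$, it decreases by one in the third and fourth quadrants. So $\partial A^0$ has three components, and the $k$-th of them passes through the points
$$(k-1,1),\qquad(k,i),\qquad(k+1,-1),\qquad(k,-i).$$

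To the $k$-th component, glue a connected surface $A_k$ of genus $2g_0$ with two boundary circles, so that $\Gamma$ acts freely on the union of the $A_k$. Each $A_k$ is a double cover of a surface of genus $g_0$ with two boundary circles. Call the resulting surface $A$, and let $\gamma_k\subset A_k$ be the components of $\partial A$. They are permuted by $\Gamma$ in the same way as the elements of $\Z/3$.

The surface $A$ is obtained from the three discs by equivariantly attaching handles of index zero and one, away from the points $(k,\pm1)$ and $(k,\pm i)$. It thus has an invariant Weinstein structure that is radial on the discs, has $A^0$ as a subdomain, and for which the trajectories through these points reach $\partial A$. We scale the Liouville form $\lambda_A$ to have integral one over each $\gamma_k$. The real and imaginary diameters of the $k$-th disc extend along the flow to arcs $\alpha_k$ and $\alpha_k'$, where
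\begin{itemize}
\item $\alpha_k$ joins $\gamma_{k-1}$ to $\gamma_{k+1}$, crossing each of $A_{k-1}$ and $A_{k+1}$ once;
\item $\alpha_k'$ has both ends on $\gamma_k$, and is disjoint from $A_l$ for $l\ne k$.
\end{itemize}

\subsection{A Weinstein domain with two Lagrangian discs}

The only points of $A$ with non-trivial stabiliser are the centres of the three discs, and their stabilisers are distinct. The diagonal action of $\Gamma$ on $A\times A$ is therefore free outside three points. These form one orbit, and near each of them the stabiliser acts on $\C^2$ as $\pm1$. Remove small round balls about these points and divide by $\Gamma$. This gives a Weinstein cobordism $Q$ with $\partial_-Q=S^3/\pm1$, together with a connected $\Gamma$-cover $\widetilde Q$.

Let $K$ and $\Lambda$ be the Legendrian knots in $S^3/\pm1$ given by the planes $\R^2$ and $i\R^2$, respectively. Their trajectories reach $\partial_+Q$, since they lift to the Lagrangians $\alpha_k\times\alpha_k$ and $\alpha_k'\times\alpha_k'$. So $Q$ is supported away from $K\cup\Lambda$. We use the same names for the resulting knots in $\partial_+Q$.

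Both planes are complex lines for the complex structure $(z,w)\mapsto(-\bar w,\bar z)$, whose Hopf fibration has Legendrian fibres. This fibration identifies $S^3/\pm1$ with $S^*S^2$, and it identifies $K$ and $\Lambda$ with two fibres.

Now let $F$ and $D$ be the intersections of $\R^2$ and $i\R^2$ with the standard ball $B^4$. Attaching a Weinstein handle along $\partial D$ gives $D^*S^2$. Here $D$ becomes a hemisphere of the zero section, while $F$ and the co-core become the fibres over the poles. We obtain a contactomorphism
$$S^*S^2\setminus\Lambda\cong S^3\setminus\partial D$$
that takes $K$ to $\partial F$. Use it to form the Weinstein domain
$$V=B^4\cup Q$$
as in Section \ref{sec:attach}. The disc $D$ extends to $V$. We denote its boundary by $\Lambda$, so that $\partial V\setminus\Lambda=\partial_+Q\setminus\Lambda$.

The inclusion $S^3\setminus\partial D\subset B^4\setminus D$ is a homotopy equivalence. Hence $\widetilde Q$ determines a connected $\Gamma$-cover of $V\setminus D$. A meridian of $D$ generates $\pi_1(S^*S^2)$, so its monodromy is a transposition.

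By a \textbf{colouring} of a subset of the base of a $\Gamma$-cover, we mean an equivariant locally constant map from its preimage to $\Z/3$. If a connected subset has a colouring, then its monodromy group fixes an element of $\Z/3$, and so has order at most two.

\begin{lem}\label{lem:V}
Up to equivalence, $V$ and $K$ satisfy the hypotheses of Theorem \ref{thm:cancel} for a layer $\T_I\subset\partial V\setminus\Lambda$. The cover is trivial over $\T_I$, and $\partial V\setminus(\Lambda\cup\Int\T_I)$ has a colouring.
\end{lem}

\begin{proof}
The ball $B^4$ is obtained from $S^1\times B^3$ by attaching a Weinstein handle with co-core $F$. Since $Q$ is supported away from $\partial F$, it can be attached before this handle. Thus $K$ is the belt circle of the last handle of $V$.

For $k\ne l$, consider the subset
$$N_{kl}=(\gamma_k\times A_l)\cup(A_k\times\gamma_l)\subset\partial(A\times A).$$
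These six sets are disjoint and are permuted freely and transitively by $\Gamma$. Each of them therefore embeds in $\partial_+Q$. They are disjoint from the lifts $\partial(\alpha'_m\times\alpha'_m)$ of $\Lambda$. The only lift of $K$ that meets $N_{kl}$ is $\partial(\alpha_m\times\alpha_m)$, where $m\ne k,l$.

Near the corner $\gamma_k\times\gamma_l$ the Liouville form is $r_1dt_1+r_2dt_2$, where we normalise $t_1$ and $t_2$ to vanish on $\alpha_m$. On $\gamma_k\times A_l$ the contact form is $dt_1+\lambda_A$, and the lift of $K$ is $\{0\}\times(\alpha_m\cap A_l)$. Apply Lemma \ref{lem:widen} to this piece, and in the same way to $A_k\times\gamma_l$. The two collars join to a layer over the arc of rays from $(r_1,r_2)=(1,-3)$ through $(1,1)$ to $(-3,1)$. This layer is wide and meets the lift of $K$ exactly in $\{t_1=t_2=0\}$. Let $\T_I$ be its image in $\partial_+Q$.

Finally, give the set $(\gamma_k\times A)\cup(A\times\gamma_k)$ the colour $k$. Sets of different colours meet only along the tori $\gamma_k\times\gamma_l$ with $k\ne l$, and these lie over $\Int\T_I$.
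\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:cancel}, the domain $W_0=V\cup_jZ$ is of Weinstein type. The disc $D$ extends to $W_0$, since $\Lambda$ is disjoint from the layer. The cover extends trivially over $Z_U$, to a connected $\Gamma$-cover of $W_0\setminus D$.

Since $j$ is a homotopy equivalence, $j(U)$ separates the two boundary tori of $\T_I$. By Proposition \ref{prop:cap}(2), $\partial W_0$ is thus obtained from $\partial V\setminus\Int\T_I$ by gluing in two disjoint connected manifolds, one along each boundary torus. The cover is trivial over both. Hence the colouring from Lemma \ref{lem:V} extends to $\partial W_0\setminus\Lambda$.

It remains to kill the fundamental group. As $W_0$ is of Weinstein type, $\partial W_0$ is connected and $\pi_1(W_0)$ is generated by finitely many loops in $\partial W_0\setminus\Lambda$. The monodromy group of $\partial W_0\setminus\Lambda$ has order two, and is generated by the monodromy of a meridian of $\Lambda$. This meridian is trivial in $\pi_1(W_0)$. After multiplying the loops by it where necessary, they all have trivial monodromy. Attach Weinstein two-handles along Legendrian representatives of these loops, and call the result $W$. It is simply connected and of Weinstein type. The cover extends over the handles, and the colouring extends to $\partial W\setminus\Lambda$.

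The monodromy $\pi_1(W\setminus D)\to\Gamma$ is surjective because the cover is connected. The image of $\pi_1(\partial W\setminus\Lambda)$ has order two because of the colouring. By Lemma \ref{lem:regular}, $D$ is not regular for any Weinstein structure. Finally, the induced cover of the exterior $X$ of $D$ is a compact connected oriented four-manifold with three boundary components. Its third homology is non-zero, so $X\simeq W\setminus D$ is not homotopy equivalent to a two-dimensional complex. \qed

\subsection{Proof of Corollary \ref{cor:main}}

(1) Take the exterior $X$.

(2) Attach a Weinstein handle to $W$ along $\Lambda$. The union of $D$ with the core is a Lagrangian sphere that meets the co-core once. The fundamental group of its complement is the quotient of $\pi_1(W\setminus D)$ by the framing curve. The framing is $-2$ relative to $D$, so this curve has trivial monodromy. The surjection to $\Gamma$ thus descends, and the image of the fundamental group of the boundary still has order two. Apply Lemma \ref{lem:regular}.

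(3) In a standard neighbourhood of $D$, take the graph of a small radial primitive of an area form. This is a symplectic disc, smoothly isotopic to $D$, and bounded by a transverse push-off of $\Lambda$. The domain $W$ is homotopic to a Stein domain \cite[Chapter 13]{CE}. Stein domains and exteriors of complex curves in them are two-handlebodies (see the last step in the proof of Proposition \ref{prop:stab}), whereas $X$ is not.

(4) Take the boundary connected sum of $D$ with a genus $g$ filling $L$ of a Legendrian $(2,2g+1)$ torus knot \cite{EHK}, placed in the symplectisation of a Darboux ball. The fundamental groups of the complements of the new surface and of its boundary are amalgamated products over a meridian. Extend the monodromy by sending all meridians of $L$ to the image of that meridian. The boundary again has monodromy of order two, and Lemma \ref{lem:regular} applies. \qed

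\section{Handles along stabilised knots (Proof of Theorem \ref{thm:ribbon})}

Write $X_{\Lambda'}$ for the result of attaching a Weinstein handle to $X$ along a Legendrian knot $\Lambda'$. We show that the handle in Corollary \ref{cor:main}(1) can never be attached along a stabilised knot. The proof uses McDuff's argument for the persistence of exceptional spheres \cite{McDuff90}. A related result for exact fillings and knots stabilised with both signs is due to Christian--Menke \cite{CM}.

\begin{prop}\label{prop:stab}
Let $X$ be a four-dimensional Liouville domain, and let $\Lambda'\subset\partial X$ be a stabilisation, of either sign, of a Legendrian knot. If $X_{\Lambda'}$ is of Weinstein type, then $X$ is homotopy equivalent to a two-dimensional complex.
\end{prop}

\begin{proof}
\emph{Step (1): A complex co-core.} The curve
$$U_2=\big\{\big(\sqrt{1/3}\,e^{-2i\theta},\sqrt{2/3}\,e^{i\theta}\big)\big\}\subset S^3\subset\C^2_{z,w}$$
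is a Legendrian unknot with $\mathtt{tb}=-2$. By \cite{EF} it is a stabilisation of the standard unknot, of either sign according to its orientation. Replace $X$ by the equivalent domain $X\natural B^4$. We may then take $\Lambda'$ to be the connected sum of its destabilisation with $U_2$. Both the one-handle and the two-handle meet $S^3$ only near $U_2$.

The completion $(M,\lambda)$ of $X_{\Lambda'}$ therefore contains the closed cone
$$\mathcal C=\{|w|^2\le\tfrac32|z|^2\}\subset\C^2$$
with its standard Liouville form. Let $e=\{w=0\}\subset\mathcal C$. Since $e\cap S^3$ and $U_2$ form a Hopf link, $e$ is a pushed-in meridional disc of $\Lambda'$. It is thus smoothly isotopic to the co-core, and $M\setminus e\simeq X$.

\emph{Step (2): Two almost complex structures.} Choose an exhausting function $\rho$ on $M$ that equals $|z|^2+|w|^2$ on $\mathcal C$ and satisfies $\zeta\rho=\rho$ outside a compact set. For $\rho_0\gg0$, choose a compatible almost complex structure $J_0$ that is standard on $\mathcal C$ and satisfies $-d\rho\circ J_0=4\lambda$ on $\{\rho\ge\rho_0\}$.

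By assumption, after increasing $\rho_0$, there is a Weinstein structure $(\lambda_1,\Phi)$ with $d\lambda_1=d\lambda$ that equals $(\lambda,\rho)$ near $\{\rho\ge\rho_0\}$. We may take it to be Stein near its critical points \cite[Section 12.3]{CE}. Away from these points, consider the compatible almost complex structures that satisfy
$$-d\Phi\circ J_1=g\lambda_1\quad\text{for some function }g>0.$$
They are the sections of a bundle with contractible fibres. We can thus choose such a $J_1$ that agrees with the Stein structure near the critical points and with $J_0$ on $\{\rho\ge\rho_0\}$. We have
$$-d(de^{m\Phi}\circ J_1)=me^{m\Phi}\big(mg\,d\Phi\wedge\lambda_1+dg\wedge\lambda_1+g\,d\lambda_1\big).$$
On $J_1$-complex lines, the two outer terms dominate the middle one when $m\gg0$. So $e^{m\Phi}$ is strictly plurisubharmonic for $J_1$, and also for small perturbations of $J_1$ inside $\{\rho\le\rho_0\}$.

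\emph{Step (3): A partial compactification.} On $\{|w|<|z|\}\subset\mathcal C$ use the coordinates $(1/z,zw)$, and add the line $\ell=\{1/z=0\}\cong\C$. This gives a manifold $\overline M=M\cup\ell$, to which $J_0$ and $J_1$ extend. The closure $\bar e$ of $e$ is an embedded $J_0$-holomorphic sphere with $\bar e\cdot\bar e=-1$ and $\bar e\cdot\ell=1$.

There is a symplectic form $\bar\omega$ on $\overline M$ that is K\"ahler on $\ell\cup\{|z|^2-|w|^2\ge\rho_0\}$ and equal to $d\lambda$ elsewhere. Indeed, the complex surface $\C^2\cup\ell$ is toric, with moment polygon
$$\{x\ge0,\ y\ge0,\ x-y\le\rho_0+1\}.$$
Take the toric K\"ahler structure \cite{Abreu} with symplectic potential
$$\tfrac12\big(x\log x-x+y\log y-y+v(x-y)\big).$$
Here $v$ is convex, vanishes on $(-\infty,\rho_0]$, and near $\tau=\rho_0+1$ differs from $(\rho_0+1-\tau)\log(\rho_0+1-\tau)$ by a smooth function. The holomorphic coordinates satisfy $|z|^2=xe^{v'(x-y)}$ and $|w|^2=ye^{-v'(x-y)}$. They therefore range over all of $\C^2$, and the structure is the flat one on $\{|z|^2-|w|^2\le\rho_0\}$.

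Let $\mathcal J$ be the space of $\bar\omega$-tame almost complex structures that equal $J_0$ outside $M_0=\{\rho<\rho_0\}$. It is connected and contains $J_0$ and $J_1$.

\emph{Step (4): Confining closed curves.} Define $\rho'=2|zw|$ on $\ell\cup\{|w|\le|z|\}$, and $\rho'=\rho$ elsewhere. This function is exhausting on $\overline M$, and is less than $\rho_0$ on $M_0$. Outside $M_0$ it is of class $C^1$, and is plurisubharmonic on both sides of $\{|w|=|z|\}$. Hence it is plurisubharmonic outside $M_0$.

Let $J\in\mathcal J$. On a closed connected $J$-holomorphic curve disjoint from $M_0$, the function $\rho'$ is constant. If the curve is non-constant, it must avoid the region where $\rho'$ is strictly plurisubharmonic. It then lies in the affine chart $(1/z,zw)$, which is impossible. So every non-constant closed curve meets $M_0$. By the maximum principle, it lies in the compact set $\{\rho'\le\rho_0\}$. Gromov compactness and generic transversality for simple curves thus hold within $\mathcal J$.

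\emph{Step (5): Persistence of the sphere.} Embedded holomorphic spheres of self-intersection $-1$ are automatically regular \cite{HLS}, so $\bar e$ persists under small perturbations of $J_0$. Choose a generic path in $\mathcal J$ from such a perturbation to a small generic perturbation $J$ of $J_1$.

Along this path, every simple sphere satisfies $2c_1-2\ge-1$, and hence $c_1\ge1$. Since $c_1(\bar e)=1$, spheres in the class of $\bar e$ are simple and cannot bubble. They are embedded by the adjunction formula, and hence regular. They therefore give an isotopy from $\bar e$ to a $J$-holomorphic sphere $\bar e_1$. By positivity of intersections, each sphere in the isotopy meets $\ell$ transversely in one point. The isotopy thus extends to an ambient isotopy preserving $\ell$. For $e_1=\bar e_1\setminus\ell$ we conclude that $M\setminus e_1\cong M\setminus e\simeq X$.

\emph{Step (6): Morse theory.} Perturb the exhausting strictly plurisubharmonic function $e^{m\Phi}$ so that it is Morse, has no critical points on $e_1$, and restricts to a Morse function on $e_1$. Its critical points have index at most two. Its restriction to $e_1$ is strictly subharmonic, so has no local maxima. A critical point of index $k$ of the restriction contributes a $(k+1)$-handle to the complement \cite[Section 6.2]{GS}. Hence $M\setminus e_1$ is built from handles of index at most two.
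\end{proof}

\begin{remark}
For a knot which is not stabilised, $U_2$ has to be replaced by the standard unknot, which lies on $\{|w|=|z|\}$. The available cone is then too small for Step (3). Theorem \ref{thm:main} shows that the conclusion can fail in this case.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:ribbon}]
Let $B'\cong S^1\times B^3$ be the exterior of $D$ in $B^4$. Then $B^4$ is obtained from $B'$ by attaching a handle with co-core $D$ along a knot $\Lambda^*$. The exterior $X$ of $D$ in $W$ is obtained from $B'$ by attaching $Q$, then $Z$, and then some two-handles, all away from a small neighbourhood of $\Lambda^*$. Inside this neighbourhood, let $\Lambda'$ be a stabilisation of a Reeb push-off of $\Lambda^*$.

Attach handles to $X$ along both $\Lambda^*$ and $\Lambda'$. The result is $W$ with one additional Weinstein handle, and the exterior of $D$ in it is $X_{\Lambda'}$. By Theorem \ref{thm:main} and Proposition \ref{prop:stab}, $X_{\Lambda'}$ is not of Weinstein type. So $D$ is not regular, by Lemma \ref{lem:regular}.

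It remains to see that $X_{\Lambda'}$ is smoothly a two-handlebody. It suffices to show this for $V_1\cup Z_U$, where $V_1=B'_{\Lambda'}\cup Q$. The manifold $B'_{\Lambda'}$ is a four-ball. In its boundary, the exterior of $K$ is a Dehn filling of the exterior of the Hopf link $\partial F\cup\partial D$, hence a solid torus. Thus $K$ is an unknot, and it bounds a standard smooth disc $F_1$. The exterior $V_2$ of $F_1$ in $V_1$ is obtained from $S^1\times B^3$ by attaching the handles of $Q$, so it is a two-handlebody. We have $V_1=V_2\cup h_1$, where $h_1$ is a two-handle with co-core $F_1$.

Incompressible tori in $\T_I$ are isotopic to the fibres of $\T_I\to I$. After a smooth isotopy, $j(U)$ therefore meets $K$ in a single vertical arc. Then $Z_U$ meets $h_1$ in a three-ball, and so $Z_U\cup h_1\cong Z_U\cong E$. This manifold meets $V_2$ in the union of a thickened one-holed torus and the attaching solid torus of $h_1$, glued along a longitudinal annulus. That union is a three-dimensional handlebody of genus two. Hence $V_1\cup Z_U$ is obtained from $V_2\sqcup E$ by attaching a one-handle and two two-handles.
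\end{proof}

\appendix
\section{Widening a toric layer (Proof of Lemma \ref{lem:widen})}\label{app}

The argument is an explicit form of the commutator construction behind the Milnor--Wood inequality; compare \cite{Giroux}. If $a=a(\phi)$ is a family of one-forms on $S$, then $d\phi+a$ is a contact form on $S\times S^1$ provided that
\begin{equation}\label{eq:contact}
d_Sa+\partial_\phi a\wedge a>0.
\end{equation}

Let $H$ be a one-holed torus. Choose closed one-forms $\nu_1,\nu_2$, supported in its interior, such that $\varpi=2\pi\,\nu_2\wedge\nu_1$ has integral two. Choose an area form $\Omega$ of integral one, and primitives $\mu_0$ of $\Omega$ and $\mu_1$ of $\varpi$. For $\epsilon>0$ and $\tau\in[0,1]$ put
$$a_{\epsilon,\tau}=\epsilon^2(\mu_0-\tau^2\mu_1)+\epsilon\tau(\nu_1\cos2\pi\phi+\nu_2\sin2\pi\phi).$$
The left-hand side of \eqref{eq:contact} is
$$\epsilon^2(\Omega-\tau^2\varpi)+\epsilon^2\tau^2\varpi+O(\epsilon^3)=\epsilon^2\Omega+O(\epsilon^3).$$
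So there is an $\epsilon_0>0$ such that \eqref{eq:contact} holds for all $\epsilon\le\epsilon_0$ and all $\tau$. Near $\partial H$ the form $a_{\epsilon,\tau}$ is independent of $\phi$, and
$$\int_{\partial H}a_{\epsilon,\tau}=\epsilon^2(1-2\tau^2).$$
Fix $g_0$ with $g_0\epsilon_0^2>4$.

Embed $g_0$ disjoint copies of $H$ in $\Int S\setminus c$, where $c$ is empty if no arc is given. Let $S'$ be the closure of their complement; note that $S'\setminus c$ is connected. We extend the forms $a_{\epsilon,\tau}$ on these copies by a $\phi$-independent form on $S'$ that has positive differential, agrees with $\beta$ near $\partial S$, and vanishes on $Tc$. Such extensions form a convex set. By Stokes' theorem, this set is non-empty precisely when
\begin{equation}\label{eq:area}
\int_Sd\beta-g_0\epsilon^2(1-2\tau^2)>0,
\end{equation}
and the left-hand side is then the area of $S'$.

Choose $\epsilon_1\le\epsilon_0$ with $g_0\epsilon_1^2<\int_Sd\beta$. Move $(\epsilon,\tau)$ from $(\epsilon_1,0)$ to $(\epsilon_1,1)$, and then to $(\epsilon_0,1)$. Inequality \eqref{eq:area} holds along this path. At its end, the area of $S'$ exceeds four. We may therefore choose the last extension to equal $r\,dt$ on a collar $[-3,1]\times S^1\subset S'$ that extends the given germ and meets $c$ in $\{t=0\}$. By convexity, the extensions can be chosen to depend smoothly on the parameter. At the start of the path the form is independent of $\phi$ on all of $S$, and we join it to $\beta$ linearly.

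We obtain a path of contact forms on $S\times S^1$ that starts at $d\phi+\beta$, is fixed near the boundary, and vanishes on the tangent line of $c\times\{0\}$. Its Gray isotopy is the identity near the boundary and preserves $c\times\{0\}$. The inverse of the time-one map, restricted to the product of the last collar with $S^1$, is the required embedding. \qed

\end{document}
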